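\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\gr}{\mathrm{gr}}\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\DR}{\mathrm{DR}}
\newcommand{\an}{\mathrm{an}}\newcommand{\lalg}{\mathrm{lalg}}
\newcommand{\bB}{\mathbf B}\newcommand{\bD}{\mathbf D}\newcommand{\bH}{\mathbf H}\newcommand{\bR}{\mathbf R}
\newcommand{\BB}{\mathbb B}\newcommand{\BG}{\mathbb G}\newcommand{\BT}{\mathbb T}
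\newcommand{\BV}{\mathbb V}\newcommand{\BA}{\mathbb A}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}\newcommand{\sL}{\mathscr L}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fP}{\mathfrak P}\newcommand{\fX}{\mathfrak X}
\newcommand{\hS}{\widehat S}

\begin{document}
\title{\textbf{Drinfeld realization of Hecke eigenspaces\\ and higher $\sL$-invariants for $\GL_n$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Pi$ be the $p$-adic Hecke eigenspace of an automorphic form on a definite unitary group whose component at $p$ is the Steinberg representation of $\GL_n(L)$ attached to an arbitrary Zelevinsky segment. Under two irreducibility assumptions on the global Galois representation $\rho$, we prove that the morphisms from the dual of $\Pi^{\an}$ to the shifted de Rham complex of the Drinfeld tower give the filtered module $D_{\dR}(\rho|_{\Gal_L})$. We deduce an equality of automorphic and Fontaine--Mazur $\sL$-invariants for the whole Hodge filtration, for all $n$, $L$ and regular weights.
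\end{abstract}

\tableofcontents

\section{Introduction}

Fix an extension $L/\Q_p$ of finite degree $d$, an integer $n\ge2$ and a large finite extension $E/\Q_p$. Write $G=\GL_n(L)$, and $\cD(G)$ for its algebra of $E$-valued locally $\Q_p$-analytic distributions. Let $\rho_L:\Gal_L\to\GL_n(E)$ be de Rham, with regular Hodge--Tate weights and indecomposable Weil--Deligne representation. It gives a locally algebraic representation $\pi_{\lalg}=\pi\otimes L(\lambda)$. Here $\pi$ is the smooth Steinberg representation of a Zelevinsky segment of length $k$, with $n=kr$.

The representation $\pi_{\lalg}$ forgets the Hodge filtration. This filtration depends on $dn(n-1)/2$ parameters, the Fontaine--Mazur $\sL$-invariants. The simple ones are seen by the $\Ext^1$-groups computed by Ding \cite{Din} for $r=1$ and by He \cite{He1,He2} for all $r$. For $r>1$, He shows that the higher extensions between generalized Steinberg representations are too few to see the others. He then asks \cite[\S6.3]{He1} for a locally analytic representation whose dual, mapped into the de Rham complex of the Drinfeld tower, produces the filtered module $D_{\dR}(\rho_L)$. This would be a $p$-adic version of Dat's theorem \cite{Dat}. Qian \cite[\S1.2.5]{Qia} asks the same for $r=1$. We show that for automorphic $\rho_L$ the Hecke eigenspace has this property.

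Let $F$ be a CM field with a place $v\mid p$ such that $F_v=L$. Let $\hS$ be the space of $p$-adic automorphic forms of a fixed tame level on a definite unitary group; the precise setting is in Section \ref{setting}. Let $\fm$ be the Hecke eigensystem of a classical form of weight $\lambda$, and $\rho:\Gal_F\to\GL_n(E)$ its Galois representation. Put $\rho_L=\rho|_{\Gal_L}$ and $\Pi=\hS[\fm]$.

\begin{hyp}\label{hyp}
The component $\pi$ of the form at $v$ is the Steinberg representation of a Zelevinsky segment. The reduction $\overline\rho$ is absolutely irreducible, and $\rho$ is absolutely irreducible on every open subgroup.
\end{hyp}

The last condition is automatic if $r=1$. We have $\Pi^{\lalg}\cong\pi_{\lalg}^{\oplus m}$ for some $m\ge1$. Let $D_n$ be the division algebra whose units act on the Drinfeld tower, and $\tau$ the Jacquet--Langlands transfer of $\pi$ to $D_n^\times$. Let $M/\breve L$ be a member of the tower whose level acts trivially on $\tau$. The weight $\lambda$ gives a local system $\BV$ on $M$ and a filtered de Rham complex $\DR=L(\lambda)^\vee\otimes\Omega_M^\bullet$.

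For a representation $X$ of $G$ and an equivariant sheaf $\cF$, let $\bH^i(X,\cF)$ be the $G$-equivariant cohomology of $M$ with coefficients in $X\otimes\cF$ (Section \ref{real}). Put
\[
\bD(X)=\bH^{n-1}(X,\DR),\qquad
\bB(X)=\mathrm{Im}\big(\bH^{n-1}(X,\BV\otimes\BB_e)\to\bH^{n-1}(X,\BV\otimes\BB_{\dR})\big).
\]
If $X$ is an admissible Banach representation, then by Lemma \ref{ext}
\[
\bD(X)=\Ext^{n-1}_{\cD(G)}\big((X^{\an})^\vee,\DR(M)\big),
\]
the space in the question of He and Qian. The $B_e$-module $\bB(X)$ carries an action of the Weil group $W_L$. It plays the role of the Hyodo--Kato realization, since $\rho_L\otimes B_e$ and the $(\varphi,N,\Gal_L)$-module $D_{\mathrm{pst}}(\rho_L)$ determine each other. We take $D_{\dR}$ over $\breve L$.

\begin{thm}\label{main}
Assume Hypothesis \ref{hyp}.
\begin{itemize}
\item[(1)] For all $a$, the group $\Ext^i_{\cD(G)}((\Pi^{\an})^\vee,\Fil^a\DR(M))$ vanishes if $i<n-1$. There are $D_n^\times$-equivariant isomorphisms, compatible as $a$ varies,
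\[
\Ext^{n-1}_{\cD(G)}\big((\Pi^{\an})^\vee,\Fil^a\DR(M)\big)\cong\tau\otimes_E\Fil^aD_{\dR}(\rho_L)^{\oplus m}.
\]
In particular $\bD(\Pi)\cong\tau\otimes_ED_{\dR}(\rho_L)^{\oplus m}$ as filtered modules.
\item[(2)] There are $D_n^\times\times W_L$-equivariant isomorphisms, compatible with (1) over $B_{\dR}$,
\[
\bH^{n-1}(\Pi,\BV)\cong\tau\otimes_E\rho_L^{\oplus m},\qquad
\bB(\Pi)\cong\tau\otimes_E(\rho_L\otimes_{\Q_p}B_e)^{\oplus m}.
\]
\item[(3)] The maps $\bD(\Pi^{\lalg})\to\bD(\Pi)$ and $\bB(\Pi^{\lalg})\to\bB(\Pi)$ are bijective.
\end{itemize}
\end{thm}

So the locally algebraic vectors provide the underlying module, and the rest of $\Pi$ provides the filtration. Put
\[
\bD_\pi=\Hom_{D_n^\times}(\tau,\bD(\pi_{\lalg})),\qquad \bB_\pi=\Hom_{D_n^\times}(\tau,\bB(\pi_{\lalg})).
\]
These are purely local objects, depending only on $\pi$ and $\lambda$. Choose an embedding $\iota:\pi_{\lalg}\to\Pi$. The \emph{automorphic $\sL$-invariant} $\sL(\Pi)$ is the filtration of $\bD_\pi$ by the submodules
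\[
\sL^a(\Pi)=\ker\Big(\bD_\pi\xrightarrow{\ \iota\ }\Hom_{D_n^\times}\big(\tau,\Ext^{n-1}_{\cD(G)}((\Pi^{\an})^\vee,(\DR/\Fil^a)(M))\big)\Big).
\]

\begin{thm}\label{linv}
Assume Hypothesis \ref{hyp}. Up to $E^\times$, there is a unique $W_L$-equivariant isomorphism of $E\otimes B_e$-modules $\bB_\pi\cong\rho_L\otimes B_e$. It induces an isomorphism $\bD_\pi\cong D_{\dR}(\rho_L)$ which, for every $\iota$, takes $\sL(\Pi)$ to the Hodge filtration.

Consequently, let $(\rho',\Pi')$ also satisfy Hypothesis \ref{hyp}, with the same $\pi_{\lalg}$ but possibly another CM field, group and level. Then $\sL(\Pi)=\sL(\Pi')$ if and only if $\rho_L\cong\rho'_L$.
\end{thm}

\begin{rmk}
We do not assume that $\rho_L$ is non-critical, and there is no condition on $p$. The $d$ flags attached to the embeddings of $L$ are recovered simultaneously, so their relative position is not lost.
\end{rmk}

\begin{rmk}
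For $r=1$, realizations of this kind are due to Schraen for $\GL_2(L)$ and $\GL_3(\Q_p)$; see \cite{Schr}. For general $n$, Qian \cite{Qia} realizes a universal filtered $(\varphi,N)$-module using the locally analytic Steinberg representation. For $n=r=2$ see Dospinescu--Le Bras \cite{DLB}, Colmez--Dospinescu--Nizio\l\ \cite{CDN} and Qiu--Su \cite{QS}. Higher $\sL$-invariants of semistable representations of $\Gal_{\Q_p}$ have been located in Hecke eigenspaces by other methods in \cite{BD} ($n=3$) and \cite{He3}.

The use of uniformization to compare $\sL$-invariants goes back to Teitelbaum and Iovita--Spie\ss; see \cite{BdS} for higher dimensions. The functor $\bH^i(-,\BV)$ is a variant of Scholze's functor \cite{Sch2}. Liu--Qian \cite{LQ} evaluate the latter on mod $p$ eigenspaces, assuming a flatness property. We prove the characteristic zero form of this property that we need (Proposition \ref{koszul}).
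\end{rmk}

\subsection*{Sketch of the proof of Theorem \ref{main}}

By Shapiro's lemma and $p$-adic uniformization, $\bH^i(\hS,\cF)$ is the cohomology of a compact Shimura variety. We have to descend from $\hS$ to $\Pi$, and then to $\Pi^{\lalg}$.

For the first step put
\[
c=dn(n+1)/2.
\]
The vanishing of an adjoint Selmer group shows that $\fm$ is locally generated by $c$ Hecke operators. A bound on Gelfand--Kirillov dimensions shows that their Koszul complex on $\hS$ is, locally at $\fm$, a resolution of $\Pi$. We prove this bound in the Appendix, by the method that Sorgdrager \cite{Sor} introduced for $n=2$. Parts (1) and (2) follow.

For the second step we resolve the locally algebraic vectors by a Chevalley--Eilenberg complex. Cartan's homotopy formula on $M$ splits off this complex, which gives (3) for $\bD$. Bosco's comparison theorem \cite{Bos} transfers the result to $\bB$.

\section{Preliminaries}

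\subsection{General notation}

Let $\breve L$ be the completed maximal unramified extension of $L$, $C$ a completed algebraic closure, and $I_L\subset W_L$ the inertia group. Put $B_e=B_{\mathrm{cris}}^{\varphi=1}$ and $D_{\dR}(-)=(-\otimes_{\Q_p}B_{\dR})^{I_L}$. The corresponding period sheaves are $\BB_e$ and $\BB_{\dR}$. The ring $B_e$ is a principal ideal domain, and its only non-zero $I_L$-stable ideal is $B_e$ \cite[Proposition 10.1.1]{FF}.

Let $\fg$ be the Lie algebra of $G$ over $\Q_p$, and $Z(\fg)$ the center of its enveloping algebra. For a compact open subgroup $H$, put $\Lambda(H)=\cO_E[[H]][1/p]$ and $\Lambda(G)=E[G]\otimes_{E[H]}\Lambda(H)$. The ring $\Lambda(H)$ is noetherian and Auslander regular \cite{Ven}. By \cite{ST}, $\cD(H)$ is flat over $\Lambda(H)$, and $(X^{\an})^\vee=\cD(H)\otimes_{\Lambda(H)}X^\vee$ for every admissible Banach representation $X$. As in \cite{He1}, $\Ext$-groups over $\cD(G)$ are taken in the category of all abstract modules.

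\subsection{The Drinfeld tower}

Let $\Omega\subset\mathbf P^{n-1}_{\breve L}$ be Drinfeld's space. Let $M\to\Omega\times\Z$ be the finite \'etale covering whose level is a fixed principal congruence subgroup of $D_n^\times$. Its components are Stein. The groups $G$ and $D_n^\times$ act on $M$, and $W_L$ acts on $M_C$. We normalize these actions as in \cite{She}.

Put $V=L(\lambda)^\vee$. It is an algebraic representation of both $G$ and $D_n^\times$. The tower attaches to it an equivariant $E$-local system $\BV$ on $M$. The universal $p$-divisible group is quasi-isogenous modulo $p$ to a constant one, which has the following consequences \cite{RZ,SW}.
\begin{itemize}
\item[(T1)] $\BV$ is de Rham. Its connection is the trivial one on $V\otimes_{\Q_p}\cO_M$, with diagonal action of $G$. So $\DR=V\otimes_{\Q_p}\Omega_M^\bullet$ has a finite filtration by complexes of equivariant vector bundles.
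\item[(T2)] $\BV\otimes\BB_e$ is a free $\BB_e$-module on $M_C$, if one forgets the group actions.
\end{itemize}

Let $q$ be the order of the residue field of $L$, and let $1-1/n\le\epsilon<1$ be rational. A vertex of the building is a class of lattices of linear forms on $L^n$. It defines an affinoid in $\Omega$ by the conditions $|\ell(z)|\ge q^{-\epsilon}|\ell'(z)|$, for all primitive $\ell,\ell'$ in the lattice. These affinoids cover $\Omega$, and their nerve is the building. Pulling them back to each copy of $\Omega$ and then to $M$, we get a $G$-stable affinoid covering of $M$. Denote its non-empty intersections by $U_\sigma$. They form finitely many $G$-orbits, with compact open stabilizers $G_\sigma$. The sections of an equivariant bundle on $U_\sigma$ form a Banach space on which $G_\sigma$ acts locally analytically. Letting $\epsilon'$ decrease to $\epsilon$ gives dagger structures $U_\sigma^\dagger$.

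\subsection{Equivariant cohomology}\label{real}

Let $\cF$ be one of $\Fil^a\DR$, $\DR/\Fil^a$, $\BV$, $\BV\otimes\BB_e$, $\BV\otimes\BB_{\dR}$. In the last three cases, $R\Gamma(U,\cF)$ means the pro-\'etale cohomology of $U_C$. To keep track of topologies we regard all vector spaces as solid, as in \cite{Bos,DN}. Tensor products of Banach spaces are therefore completed, and group cohomology is continuous cohomology.

For a solid $E$-representation $X$ of $G$, the functor $U\mapsto X\otimes_E R\Gamma(U,\cF)$ on quasi-compact open subsets satisfies descent. Let $R\Gamma(M,X\otimes\cF)$ be the global sections of the resulting sheaf, and put
\[
\bR(X,\cF)=R\Gamma\big(G,R\Gamma(M,X\otimes\cF)\big).
\]
We write $\bH^i(X,\cF)$ for the abstract module underlying its $i$-th cohomology. The \v Cech complex gives $\bR(X,\cF)$ a finite filtration with graded pieces
\begin{equation}\label{pieces}
R\Gamma\big(G_\sigma,X\otimes R\Gamma(U_\sigma,\cF)\big)[-\dim\sigma].
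\end{equation}
The trivial $\Lambda(G_\sigma)$-module has a finite resolution by finitely generated projective modules, so $R\Gamma(G_\sigma,-)$ commutes with filtered colimits. Hence $\bR(-,\cF)$ commutes with direct sums, and we may replace $U_\sigma$ by $U_\sigma^\dagger$. The Poincar\'e lemma \cite{Sch1} gives a natural map $\bR(X,\DR)\to\bR(X,\BV\otimes\BB_{\dR})$.

\begin{lem}\label{ext}
Let $X$ be an admissible Banach representation, and let $\cF$ be $\Fil^a\DR$ or $\DR/\Fil^a$. Then $\bH^i(X,\cF)=\Ext^i_{\cD(G)}((X^{\an})^\vee,\cF(M))$.
\end{lem}
\begin{proof}
The \v Cech complex $\check C$ of $\cF$ is a complex of $\cD(G)$-modules quasi-isomorphic to $\cF(M)$. By flatness, the right side is $\Ext^i_{\Lambda(G)}(X^\vee,\check C)$. For a Banach space $K$ we have $X\otimes K=R\underline{\Hom}(X^\vee,K)$. So the left side is the same $\Ext$-group, taken in solid modules. The terms of $\check C$ are finite sums of modules coinduced from the $G_\sigma$, and $X^\vee$ has a finite resolution by finitely generated projective $\Lambda(G_\sigma)$-modules. Hence the forgetful map between the two $\Ext$-groups is bijective.
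\end{proof}

\begin{lem}\label{shapiro}
If $\Gamma\subset G$ is discrete, cocompact and torsion-free, then $\bR(\mathcal C(\Gamma\backslash G,E),\cF)=R\Gamma(\Gamma\backslash M,\cF)$.
\end{lem}
\begin{proof}
Evaluation at $1$ gives a map to $R\Gamma(\Gamma,R\Gamma(M,\cF))=R\Gamma(\Gamma\backslash M,\cF)$. Put $K=R\Gamma(U_\sigma,\cF)$. It is a complex of colimits of Fr\'echet spaces, so $\mathcal C(G_\sigma,E)\otimes K=\mathcal C(G_\sigma,K)$ is coinduced from the trivial group. The group $G_\sigma$ acts freely on $\Gamma\backslash G$. So on both sides the orbit of $\sigma$ contributes one copy of $K$ for each element of $\Gamma\backslash G/G_\sigma$, and the map is an isomorphism on graded pieces.
\end{proof}

\section{Realizations of locally algebraic vectors}

\subsection{The de Rham realization}

\begin{pro}\label{cartan}
Let $X$ be a finite sum of spaces $\mathcal C(\Gamma\backslash G,E)$ as in Lemma \ref{shapiro}. Let $\cA$ be the space of smooth vectors of $X\otimes V$, so that $\cA\otimes L(\lambda)\subset X$. There is an isomorphism, functorial in $X$,
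\[
\bH^i(\cA\otimes L(\lambda),\DR)\cong\bigoplus_j\bH^{i-j}(X,\DR)\otimes_{\Q_p}H^j(\fg,\Q_p),
\]
whose component with $j=0$ is induced by the inclusion.
\end{pro}
\begin{proof}
Put $Y=X\otimes V$, and write $\Omega^\bullet$ for $E\otimes_{\Q_p}\Omega_M^\bullet$. Then $\bR(X,\DR)=\bR(Y,\Omega^\bullet)$. The space $H^i_{\dR}(U_\sigma^\dagger)$ is finite-dimensional \cite{GK}. It is a smooth representation of $G_\sigma$, since vector fields act trivially on de Rham cohomology. The tensor product of a smooth representation with a non-trivial irreducible algebraic one has no $G_\sigma$-cohomology. So in (\ref{pieces}) only the trivial summand of $L(\lambda)\otimes V$ contributes, and $\bR(\cA\otimes L(\lambda),\DR)=\bR(\cA,\Omega^\bullet)$.

As a representation of $G_\sigma$, the space $Y^{\an}$ is a finite sum of copies of $\mathcal C^{\an}(G_\sigma,E)$. By the locally analytic Poincar\'e lemma, the Chevalley--Eilenberg complex $\wedge^\bullet\fg^*\otimes Y^{\an}$ resolves $\cA$. Let $K$ be a Banach space with a locally analytic action of $G_\sigma$. The usual change of variables identifies $\mathcal C^{\an}(G_\sigma,E)\otimes K$ with the same space for the trivial action on $K$. Moreover $R\Gamma(G_\sigma,\mathcal C^{\an}(G_\sigma,E))=E$, because $\cD(G_\sigma)$ is flat over $\Lambda(G_\sigma)$. Thus $Y^{\an}\otimes K$ is acyclic and has the same invariants as $Y\otimes K$. It follows that $\bR(\cA,\Omega^\bullet)$ is the total \v Cech complex of the complexes
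\[
A_\sigma=\big(\wedge^\bullet\fg^*\otimes Y^{\an}\otimes\Omega^\bullet(U_\sigma)\big)^{G_\sigma}.
\]

We now use the Mathai--Quillen--Kalkman conjugation \cite{Kal}. Choose a basis of $\fg$, with dual basis $\theta^a$ and structure constants $c_{ab}^l$; repeated indices are summed. Let $L_a^\wedge$, $L_a^Y$ and $L_a$ be the actions of the basis vectors on the three factors. Let $i_a$ be the contractions on $\Omega^\bullet$, so that $L_a=di_a+i_ad$ and $[L_a,i_b]=c_{ab}^li_l$. The differential of $A_\sigma$ is
\[
\delta=d_\fg+\theta^aL_a^Y+d,\qquad d_\fg=\tfrac12\theta^aL_a^\wedge .
\]
The operator $\kappa=\theta^ai_a$ is nilpotent and $G$-equivariant, and it commutes with the \v Cech differential. With $Q=\frac12c_{ab}^l\theta^a\theta^bi_l$ we have
\[
[\kappa,d]=\theta^aL_a,\quad[\kappa,d_\fg]=Q,\quad[\kappa,\theta^aL_a]=-2Q,\quad[\kappa,\theta^aL_a^Y]=[\kappa,Q]=0.
\]
Hence $e^\kappa\delta e^{-\kappa}=d_\fg+\theta^a(L_a^Y+L_a)+d$. On invariant vectors $L_a^Y+L_a=-L_a^\wedge$, so this operator equals $-d_\fg+d$ on $A_\sigma$.

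By complete reducibility, $(\wedge^\bullet\fg^*,-d_\fg)$ is the sum of $H^\bullet(\fg,\Q_p)$ and a $G$-equivariantly contractible complex. This gives the isomorphism. The map induced by $\cA\subset Y$ is reduction modulo $\wedge^{>0}\fg^*$, and $e^\kappa$ reduces to the identity. This proves the last assertion.
\end{proof}

\subsection{The $B_e$-realization}

\begin{pro}\label{basechange}
Let $X$ be the tensor product of a smooth representation and an algebraic one. The natural maps
\[
\bH^i(X,\BV\otimes\BB_e)\otimes_{B_e}B_{\dR}\longrightarrow\bH^i(X,\BV\otimes\BB_{\dR})\longleftarrow\bH^i(X,\DR)\otimes_{\breve L}B_{\dR}
\]
are bijective.
\end{pro}
\begin{proof}
We use the following result of Bosco \cite[Theorems 1.4 and 1.6, Remark 1.5]{Bos}. Let $U^\dagger$ be a smooth dagger affinoid over $\breve L$. Then $H^i(U_C^\dagger,\BB_e)$ is the module of sections, away from $\infty$, of the vector bundle on the Fargues--Fontaine curve attached to $H^i_{\mathrm{HK}}(U_C^\dagger)$. Moreover the natural maps give isomorphisms
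\[
H^i(U_C^\dagger,\BB_e)\otimes_{B_e}B_{\dR}\cong H^i(U_C^\dagger,\BB_{\dR})\cong H^i_{\dR}(U^\dagger)\otimes_{\breve L}B_{\dR}.
\]
By (T1) and (T2), these isomorphisms also hold for $U_\sigma^\dagger$ with coefficients in $\BV$.

The representation $X$ is a direct sum of finite-dimensional representations of $G_\sigma$. The functor $R\Gamma(G_\sigma,-)$ is computed by finitely generated projective modules. So the formation of (\ref{pieces}) commutes with the flat extensions $B_e\to B_{\dR}$ and $\breve L\to B_{\dR}$, and the result follows.
\end{proof}

\section{Hecke eigenspaces}

\subsection{The global setting}\label{setting}

Let $F^+$ be a totally real field with a single place above $p$, of completion $L$. Let $F_0$ be an imaginary quadratic field in which $p$ splits as $uu^c$. Put $F=F^+F_0$, and let $v$ be the place of $F$ above $u$. Let $\BG/\Q$ be the unitary similitude group of a totally definite hermitian space of rank $n$ over $F$. Then $\BG(\Q_p)=G\times\Q_p^\times$, where the second factor is the central subgroup $F_{0,u^c}^\times$. For a neat compact open subgroup $U^p\subset\BG(\BA^{\infty,p})$, put
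\[
\hS=\mathcal C\big(\BG(\Q)\backslash\BG(\BA^\infty)/U^p\Z_p^\times,E\big)=\bigoplus_s\mathcal C(\Gamma_s\backslash G,E).
\]
The sum is finite, and the $\Gamma_s$ are discrete, cocompact and torsion-free.

Fix a finite set $S$ containing $p$ and all bad primes. Let $\cH$ be the $\cO_E$-algebra of spherical Hecke operators at the primes outside $S$ that split in $F_0$. Let $\BT$ be the closure of its image in $\End(\hS)$ for pointwise convergence. It is a finite product of profinite local rings. We view $\fm$ as a maximal ideal of $\BT[1/p]$, with residue field $E$.

Classical eigensystems have conjugate self-dual Galois representations \cite{Shi,CH}. These are de Rham, with the regular weights prescribed by the weight of the form. For irreducible $\rho$, local-global compatibility and purity hold at all finite places \cite{Car1,Car2}. We normalize as in \cite{HT}, so that the Weil--Deligne representation of $\rho_L$ corresponds to $\pi^\vee\otimes|\det|^{(1-n)/2}$. The space $\cA$ of smooth vectors of $\hS\otimes V$ consists of classical forms. It is semisimple for the joint action of $\BT[1/p]$ and $G$, and $\cA_\fm\cong\pi^{\oplus m}$. We have $\Pi^{\lalg}=\cA_\fm\otimes L(\lambda)$.

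From now on we assume Hypothesis \ref{hyp}.

\subsection{A resolution of the eigenspace}

In this subsection we replace $\BT$ by its local factor attached to $\overline\rho$, and $\hS$ by the corresponding summand. Since $\overline\rho$ is absolutely irreducible, there is a conjugate self-dual representation $\rho_\BT:\Gal_F\to\GL_n(\BT)$ that interpolates the classical ones. The center gives a character $\omega:F_0^\times\backslash(\BA_{F_0}^\infty)^\times\to\BT^\times$. The ring $\BT$ is a quotient of the deformation ring of the pair $(\overline\rho,\overline\omega)$, so it is noetherian.

\begin{lem}\label{tangent}
The maximal ideal of $\BT[1/p]_\fm$ is generated by $c=dn(n+1)/2$ elements $t_1,\dots,t_c\in\BT$.
\end{lem}
\begin{proof}
A tangent vector at $\fm$ gives a class in $H^1(\Gal_{F^+,S},\ad\rho)$ and an additive character $\alpha$, the derivative of $\log\omega$. It is determined by these two. The restriction of $\omega$ to the elements $z/z^c$ is determined by $\det\rho_\BT$. So if the class vanishes, then $\alpha=\alpha^c$. As $\alpha$ is unramified at $u^c$, it is then unramified everywhere, hence zero. It therefore suffices to bound the dimension of $H^1(\Gal_{F^+,S},\ad\rho)$ by $c$.

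The derived group of the connected monodromy group of $\rho$ acts irreducibly. So $\rho$ is irreducible on $\Gal_{F(\mu_{p^\infty})}$. Under this condition, Thorne \cite{Tho} proves that $H^1_f(F^+,\ad\rho)=0$. Thus the global $H^1$ injects into the sum of the local quotients $H^1/H^1_f$. By purity and duality, the local groups $H^2$ vanish. The local Euler characteristic formula then shows that the quotients away from $p$ vanish, and that the one at $p$ has dimension $dn^2-dn(n-1)/2=c$.
\end{proof}

The next lemma is due to Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS}. We recall the argument. Let $\fX$ be the rigid generic fiber of $\mathrm{Spf}\,\BT$.

\begin{lem}\label{infchar}
The action of $\BT$ on $\hS^{\an}$ extends to $\cO(\fX)$, and $Z(\fg)$ acts through a homomorphism $\zeta:Z(\fg)\to\cO(\fX)$.
\end{lem}
\begin{proof}
Let $H\subset G$ be a uniform open subgroup. The dual of the unit ball of $\hS$ is finite free over $\cO_E[[H]]$. Extend scalars to one of the Banach algebras whose limit is $\cD(H)$. Then $\BT$ acts by operators of norm $\le1$, and a power of its maximal ideal acts by operators of norm $<1$. So the action extends to $\cO(\fX)$. Passing to the limit gives the first assertion.

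The Sen polynomials of $\rho_\BT|_{\Gal_L}$ and the Harish-Chandra isomorphism define $\zeta$. At a classical point of weight $\mu$, it specializes to the infinitesimal character of $L(\mu)$. Now $\BT$ acts semisimply on $\Hom_H(L(\mu),\hS)$ through such points. So $z-\zeta(z)$ kills all $H$-algebraic vectors. These are dense in $\hS^{\an}$, since polynomials are dense in $\mathcal C^{\an}(H,E)$.
\end{proof}

Let $K^\bullet$ be the Koszul complex of $t_1,\dots,t_c$ on $\hS$, in degrees $0,\dots,c$. Its cohomology groups are admissible Banach representations and modules over $\BT[1/p]/(t_1,\dots,t_c)$. The point $\fm$ is isolated and reduced in the spectrum of this ring. So the localization $H^j(K^\bullet)_\fm$ is a direct summand of $H^j(K^\bullet)$, and it is killed by $\fm$.

\begin{pro}\label{koszul}
We have $H^0(K^\bullet)_\fm=\Pi$, and $H^j(K^\bullet)_\fm=0$ for $j>0$.
\end{pro}
\begin{proof}
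The first assertion is clear. The second is a variant of the miracle flatness argument of \cite{GN}. Put $\Lambda=\Lambda(H)$, $P_\bullet=(K^\bullet)^\vee$ and $N_j=H_j(P_\bullet)_\fm$. The terms of $P_\bullet$ are finite free over $\Lambda$. By flatness, $\cD(H)\otimes_\Lambda N_j$ is a summand of the Koszul homology of $(\hS^{\an})^\vee$. It is thus a module over $\cO(\fX)/\fm\cO(\fX)=E$. By Lemma \ref{infchar}, $Z(\fg)$ acts on it by a character. Theorem \ref{gk} gives
\[
\Ext^i_\Lambda(N_j,\Lambda)=0\qquad\text{for }i<c\text{ and all }j.
\]
The complex $P^*=\Hom_\Lambda(P_\bullet,\Lambda)$ lies in degrees $0,\dots,c$. The spectral sequence $\Ext^i_\Lambda(N_j,\Lambda)\Rightarrow H^{i+j}(P^*)_\fm$ shows that its localized cohomology lies in degree $c$, where it equals $N'=\Ext^c_\Lambda(N_0,\Lambda)$. Dualizing again gives $N_j=\Ext_\Lambda^{c-j}(N',\Lambda)$. For $j>0$ this vanishes by the Auslander condition.
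\end{proof}

\subsection{Cohomology of the uniformized Shimura variety}

Put $\mathcal Y=\coprod_s\Gamma_s\backslash M$. Let $\BG'$ be the inner form of $\BG$ with $D_n^\times$ in place of $G$, with signature $(1,n-1)$ at one real place, and unchanged elsewhere. Its Shimura variety $\mathrm{Sh}/F$ of the corresponding level is smooth and projective. By \cite[Theorem 6.50]{RZ} there is an isomorphism $\mathrm{Sh}^{\mathrm{rig}}_{\breve L}\cong\mathcal Y$, equivariant for $\cH$ and $D_n^\times$; see also \cite[\S2]{She}. It identifies $\BV$ with the automorphic local system of weight $V$. We let $W_L$ act on $\mathcal Y_C$ through $M_C$.

\begin{pro}\label{shimura}
The algebra $\cH$ acts semisimply on $H^i(\mathcal Y_C,\BV)$. The $\fm$-eigenspace vanishes for $i\ne n-1$. For $i=n-1$ it is isomorphic to $\tau\otimes\rho_L^{\oplus m}$ as a representation of $D_n^\times\times W_L$.
\end{pro}
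\begin{proof}
Semisimplicity follows from Matsushima's formula. By comparison with Betti cohomology, the actions of $\cH$ and $D_n^\times$ can be computed with $\ell$-adic coefficients, $\ell\ne p$. There is then a spectral sequence of smooth extension groups \cite[\S3]{She}
\[
\Ext^a_G\big(H_c^{2n-2-b}(M_C,\overline\Q_\ell),\cA\big)\Rightarrow H^{a+b}.
\]
Recall that $\cA_\fm=\pi^{\oplus m}$. By \cite[Theorem 4.1.2, Proposition 2.1.17]{Dat}, the group $\Ext^a_G(H_c^{n-1+i},\pi)$ is $\tau^{\oplus r}$ if $0\le a=i\le k-1$, and zero otherwise. So the eigenspace lies in degree $n-1$. In the cohomology of $\mathrm{Sh}_{\overline F}$ it has the form $\tau\otimes R$, where $R$ is a representation of $\Gal_F$ of dimension $nm$.

By \cite{Kot}, the semisimplification of $R$ is $(\rho\otimes\chi)^{\oplus m}$, where $\chi$ is the character coming from the similitude factor. We show that $R$ is semisimple, following \cite{FN}. Let $\mathcal G$ be its connected monodromy group, and $T\subset\mathcal G$ a maximal torus. By the congruence relation \cite{Wed} and Chebotarev's theorem, every $g\in\mathcal G$ is killed by its characteristic polynomial on $\rho\otimes\chi$. The Hodge--Tate weights are distinct, so by Sen's theorem $T$ has $n$ distinct weights on $\rho\otimes\chi$. If a unipotent $g\in\mathcal G$ commutes with $T$, then $tg$ is semisimple for generic $t\in T$, so $g=1$. Hence $T$ has no zero weight on the Lie algebra of the unipotent radical of $\mathcal G$.

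On the other hand, the constituents of this Lie algebra occur in $\rho\otimes\rho^\vee$. Since $\mathcal G$ acts irreducibly on $\rho\otimes\chi$, the center of its reductive quotient acts trivially on them. So each of them has a zero weight. The unipotent radical is therefore trivial, and $R\cong(\rho\otimes\chi)^{\oplus m}$.

Finally, the descent datum of $\mathrm{Sh}$ is the product of that of $M$ and that of the similitude factor. On the eigenspace, the latter contributes exactly $\chi|_{W_L}$ \cite[Lemma 3.1 and its proof]{She}.
\end{proof}

The space $\mathcal Y$ is proper and smooth, and $\BV$ is de Rham and has a lattice. Write $H^i=H^i(\mathcal Y_C,\BV)$. Scholze's comparison and degeneration theorems \cite[Theorem 8.4]{Sch1} and Lemma \ref{shapiro} give compatible identifications
\begin{equation}\label{comp}
\begin{aligned}
\bH^i(\hS,\BV)&=H^i,&\qquad\bH^i(\hS,\Fil^a\DR)&=\Fil^aD_{\dR}(H^i),\\
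\bH^i(\hS,\BV\otimes\BB_e)&=H^i\otimes B_e,&\bH^i(\hS,\BV\otimes\BB_{\dR})&=H^i\otimes B_{\dR}.
\end{aligned}
\end{equation}
For $\BB_e$ one uses the exact sequence $0\to\Q_p\to\BB_e\to\BB_{\dR}/\BB_{\dR}^+\to0$. The ring $\BT$ acts on the left sides by functoriality.

\begin{lem}\label{hecke}
The localization at $\fm\subset\BT[1/p]$ of each module in (\ref{comp}) is its $\fm$-eigenspace for $\cH$, and is killed by $\fm$.
\end{lem}
\begin{proof}
All these modules embed $\BT$-equivariantly in $\bH^i(\hS,\DR)\otimes B_{\dR}$. So it suffices to treat $\bH^i(\hS,\DR)$. This is the cohomology of a complex built from the Banach spaces $(\hS\otimes\DR^j(U_\sigma))^{G_\sigma}$. It is finite-dimensional over $\breve L$, hence Hausdorff, so $\BT$ acts continuously on it. The image of $\cH[1/p]$ in its endomorphisms is a semisimple $E$-algebra of finite dimension. It is closed, so it is also the image of $\BT[1/p]$. A continuous character of $\BT$ is determined by its restriction to $\cH$, and the lemma follows.
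\end{proof}

\section{Drinfeld realization and $\sL$-invariants}

\subsection{Proof of Theorem \ref{main}}

Let $\cF$ be one of the sheaves in (\ref{comp}). Morphisms of admissible Banach representations are strict. So there are two $\BT$-equivariant spectral sequences with the same abutment $\bH^{i+j}(K^\bullet,\cF)$, whose second pages are
\[
\bH^i\big(H^j(K^\bullet),\cF\big)\qquad\text{and}\qquad H^j\big(\bH^i(K^\bullet,\cF)\big).
\]
Localize them at $\fm$. By Proposition \ref{koszul}, the first reduces to the groups $\bH^i(\Pi,\cF)$. The second becomes the Koszul cohomology of $t_1,\dots,t_c$ on $\bH^i(\hS,\cF)_\fm$. By Proposition \ref{shimura} and Lemma \ref{hecke}, this module vanishes for $i\ne n-1$, and all $t_j$ act on it by zero. Therefore
\[
\bH^{n-1+j}(\Pi,\cF)\cong\bH^{n-1}(\hS,\cF)[\fm]\otimes\wedge^jE^c\qquad(j\in\Z).
\]
For $j=0$ this isomorphism is induced by $\Pi\subset\hS$. It is thus equivariant, and compatible with the maps between the various $\cF$. Parts (1) and (2) now follow from (\ref{comp}), Proposition \ref{shimura} and Lemma \ref{ext}.

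For (3), apply Proposition \ref{cartan} to $X=\hS$ and localize at $\fm$. The left side becomes $\bH^i(\Pi^{\lalg},\DR)$, because $\cA$ is the direct sum of its eigenspaces. For $i=n-1$, only the term $j=0$ survives on the right. Hence $\bD(\Pi^{\lalg})\to\bD(\hS)_\fm=\bD(\Pi)$ is bijective.

By Proposition \ref{basechange}, $\Pi^{\lalg}$ and $\Pi$ then have the same $\bH^{n-1}(-,\BV\otimes\BB_{\dR})$, and $\bB(\Pi^{\lalg})$ spans it over $B_{\dR}$. So $\bB(\Pi^{\lalg})$ is an $I_L$-stable submodule of full rank in the finite free $B_e$-module $\bB(\Pi)$. The annihilator of the quotient is a non-zero $I_L$-stable ideal, so it is $B_e$. Thus the quotient vanishes. \qed

\subsection{Proof of Theorem \ref{linv}}

Put $W=\Hom_G(\pi_{\lalg},\Pi)$, so that $\Pi^{\lalg}=\pi_{\lalg}\otimes W$ and $\dim W=m$. Theorem \ref{main} gives an isomorphism
\[
\Psi:\bB_\pi\otimes_EW\xrightarrow{\ \sim\ }(\rho_L\otimes B_e)\otimes_EE^m .
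\]
Extend scalars to $B_{\dR}$ and take $I_L$-invariants. By Proposition \ref{basechange} we get an isomorphism $\bD_\pi\otimes W\cong D_{\dR}(\rho_L)\otimes E^m$. It takes the filtration defined by the groups $\bH^{n-1}(\Pi,\Fil^a\DR)$ to the Hodge filtration.

The $W_L$-equivariant endomorphisms of $\rho_L\otimes B_e$ form the space $D_{\mathrm{cris}}(\ad\rho_L)^{\varphi=1}$. This is the endomorphism algebra of the Weil--Deligne representation of $\rho_L$. It equals $E$, because $\pi$ is attached to a single segment. So every direct summand of $(\rho_L\otimes B_e)^{\oplus m}$ is a sum of copies of $\rho_L\otimes B_e$. Comparing ranks gives an isomorphism $\psi:\bB_\pi\cong\rho_L\otimes B_e$, unique up to $E^\times$. For the same reason $\Psi=\psi\otimes g$ for an isomorphism $g:W\cong E^m$.

By the long exact sequence for $\Fil^a\DR\subset\DR$, an element $x\in\bD_\pi$ lies in $\sL^a(\Pi)$ if and only if $\psi(x)\otimes g(\iota)$ lies in $\Fil^aD_{\dR}(\rho_L)\otimes E^m$. Since $g(\iota)\ne0$, this means $\psi(x)\in\Fil^aD_{\dR}(\rho_L)$.

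The uniqueness of $\psi$ shows that $\sL(\Pi)$ depends only on $\rho_L$. Conversely, the fundamental exact sequence gives
\[
\rho_L|_{W_L}\cong\bB_\pi\cap\Fil^0(\bD_\pi\otimes_{\breve L}B_{\dR}),
\]
where $\bD_\pi$ is filtered by $\sL(\Pi)$. So $\sL(\Pi)$ determines $\rho_L$. \qed

\subsection{Comparison with Gehrmann's definition}

Let $v_I^{\lalg}=v_I^\infty\otimes L(\lambda)$, for $I\subset\{r,2r,\dots,(k-1)r\}$, be the generalized Steinberg representations of the segment \cite{He1}. Thus $v_\emptyset^\infty=\pi$.

\begin{pro}
The group $\Ext^i_{\cD(G)}((\Pi^{\an})^\vee,(v_I^{\lalg})^\vee)$ vanishes for $i<|I|$. For $i=|I|$ it has dimension $m$, and $\Pi\subset\hS$ identifies it with the $\fm$-eigenspace in $\bigoplus_sH^{|I|}(\Gamma_s,(v_I^{\lalg})^\vee)$.
\end{pro}
\begin{proof}
By flatness we may work over $\Lambda(G)$ with the Banach duals. The module $\Lambda(G)$ is free over $E[\Gamma_s]$, and $\hS^\vee=\bigoplus_s\Lambda(G)\otimes_{E[\Gamma_s]}E$. So $\Ext^i_{\Lambda(G)}(\hS^\vee,(v_I^{\lalg})^\vee)$ is the stated group cohomology. Resolving $v_I^\infty$ by compact inductions from compact open subgroups identifies it, $\BT$-equivariantly, with the smooth extension group $\Ext^i_G(v_I^\infty,\cA)$. By \cite[\S7.4]{He1}, the smooth group $\Ext^i_G(v_I^\infty,\pi)$ vanishes for $i<|I|$ and is a line for $i=|I|$. Now apply the two spectral sequences of $K^\bullet$ as in the proof of Theorem \ref{main}.
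\end{proof}

Let $\Sigma\subset\Pi^{\an}$ be a closed subrepresentation. Its embedding gives a class in $\bigoplus_sH^0(\Gamma_s,\Sigma^\vee)$. By the proposition, an element of $\Ext_G^{|I|}(v_I^{\lalg},\Sigma)$ annihilates this class if and only if it dies in $\Ext_G^{|I|}(v_I^{\lalg},\Pi^{\an})$. So the annihilators that define $\sL$-invariants in the style of \cite{Geh} and \cite[\S6.2]{He1} can be read from the representation $\Pi$ alone.

\section{Further expectations}

Our answer to the question of He and Qian covers the $\rho_L$ that come from automorphic forms as in Hypothesis \ref{hyp}. For other $\rho_L$ we expect the same statement for patched eigenspaces, but we have not proved it. We show that $\sL(\Pi)$ is local, but not that $\Pi$ itself is. We also do not treat the second question of \cite[\S6.3]{He1}, on a universal filtered module for $r>1$.

\section{Appendix}

The purpose of this appendix is the following bound, used in Proposition \ref{koszul}. Sorgdrager \cite{Sor} proves it for $n=2$ and $p>2$. The idea of computing symbols of Casimir elements for an Iwahori valuation, at radii close to $1$, is his.

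\begin{thm}\label{gk}
Let $H\subset G$ be a compact open subgroup and $N$ a finitely generated $\Lambda(H)$-module. Assume that $Z(\fg)$ acts on $\cD(H)\otimes_{\Lambda(H)}N$ by a character. Then $\Ext^i_{\Lambda(H)}(N,\Lambda(H))=0$ for $i<c$.
\end{thm}

\subsection{A nilpotent cone}

The next lemma is a variant of Laumon's computation of the dimension of the global nilpotent cone \cite{Lau}.

\begin{lem}\label{cone}
Let $\Bbbk$ be an algebraically closed field and $e\ge1$. Let $\cN$ be the variety of nilpotent matrices $A=A_0+A_1u+\dots+A_eu^e\in M_n(\Bbbk[u])$ with $A_0$ upper triangular and $A_e$ strictly lower triangular. Then $\dim\cN\le en(n-1)/2$.
\end{lem}
\begin{proof}
We may assume $\Bbbk$ uncountable. Consider three sheaves of matrices on $\mathbf P^1$.
\begin{itemize}
\item $\cP\subset M_n(\cO)$: upper triangular at $0$ and lower triangular at $\infty$.
\item $\cE_0\subset M_n(\cO)$: strictly upper triangular at $0$ and strictly lower triangular at $\infty$.
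\item $\cE$: equal to $\cP$ away from $\infty$, and to $u^e\cE_0$ near $\infty$.
\end{itemize}
Then $\cN\subset H^0(\cE)$ and $[\cP,\cE]\subset\cE$. We have $\cP\cong\cO^n\oplus\cO(-1)^{n^2-n}$, so $H^1(\cP)=0$. The pairing $\mathrm{tr}(AB)\,du/u$ identifies $\cE_0$ with the Serre dual of $\cP$.

To $A\in\cN$ attach the flag of subbundles $F_i=\ker A^i$ of $\cO^n$. Fix their ranks and degrees. Fix also the orbit of the flag at $0$ under the upper Borel subgroup, and at $\infty$ under the lower one. Let $Z$ be the scheme of pairs $(A,F_\bullet)$, where $F_\bullet$ is a flag with these invariants, $A\in H^0(\cE)$ and $AF_i\subset F_{i-1}(e\infty)$. There are countably many such $Z$, and the condition $F_i=\ker A^i$ is open in each. So it suffices to bound the tangent space of $Z$ at a point satisfying this condition.

Let $\fp\subset M_n(\Bbbk(u))$ be the parabolic subalgebra of $F_\bullet$, and $\fn$ its nilradical. Put $\cQ=\cP/(\cP\cap\fp)$. The first order deformations of $F_\bullet$ within the fixed orbits form $H^0(\cQ)$. So the tangent space is $H^0(\cT)$, where
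\[
\cT=\{(A',y)\in\cE\oplus\cQ:\ A'\equiv[y,A]\bmod\fn\}.
\]
The map $\cP\to\cT$, $y\mapsto([y,A],y)$, shows that $0\to\cE\cap\fn\to\cT\to\cQ\to0$ is exact. The centralizer of $A$ lies in $\fp$ and has dimension $\sum_i\mathrm{rk}(F_i/F_{i-1})^2=\dim\fp-\dim\fn$. Hence $[\fp,A]=\fn$, and $\cP\to\cT$ is generically surjective. It follows that $H^1(\cT)=0$. By Serre duality,
\[
\dim H^0(\cT)=\chi(\cE\cap\fn)+\chi(\cQ)=\chi(\cE\cap\fn)-\chi(\cE_0\cap\fn).
\]
A nilpotent triangular matrix is strictly triangular, so $\cE\cap\fn=(\cE_0\cap\fn)(e\infty)$. The difference is therefore $e\dim\fn\le en(n-1)/2$.
\end{proof}

\subsection{Proof of Theorem \ref{gk}}

We may shrink $H$. By flatness the assumption passes to subquotients, so we may also assume $N$ cyclic. Write $N=(\cO_E[[H]]/I)[1/p]$, where the quotient $\cO_E[[H]]/I$ is $p$-torsion-free.

\medskip\noindent\textbf{Step 1: filtrations.}
Let $e$ and $f$ be the ramification index and the residue degree of $L$, and put $h=ne$. Let $k_L$ and $k_E$ be the residue fields. Put
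\[
\fP^a=\{A\in M_n(L):\ n\,\mathrm{val}_L(A_{ij})+j-i\ge a\text{ for all }i,j\},
\]
so that $\fP^{a+h}=p\fP^a$. Take $H=1+p^s\fP^1$ with $s\ge2$. Choose $dn^2$ elements $x_i\in\fP^{a_i}$, with $1\le a_i\le h$, that induce $\F_p$-bases of $\fP^a/\fP^{a+1}$ for $1\le a\le h$. Put
\[
Y_i=p^sx_i\in\fg,\qquad g_i=\exp Y_i,\qquad b_i=g_i-1,\qquad\omega_i=\frac1{p-1}+\frac{2a_i-1}{2h}.
\]
Thus $1/(p-1)<\omega_i<p/(p-1)$. The subgroups $1+p^s\fP^a$ define a $p$-valuation on $H$, for which the $g_i$ form an ordered basis with values $\omega_i$. For an integer $\nu\ge2$ put
\[
w_\nu\Big(\sum_\alpha c_\alpha b^\alpha\Big)=\min_\alpha\Big(\mathrm{val}_p(c_\alpha)+p^{-\nu}\sum_i\alpha_i\omega_i\Big).
\]
This defines a ring filtration on $\cD(H)$ \cite[\S4]{ST}. The commutator $g$ of $g_i$ and $g_j$ lies in $H^{p^s}$, so
\[
w_\nu(g-1)\ge\min\big(1,p^{s-\nu}/(p-1)\big)>p^{-\nu}(\omega_i+\omega_j).
\]
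Hence the graded ring is the commutative polynomial ring $k_E[\varepsilon^{\pm1}][X]$. Here $X_i$ is the symbol of $b_i$, and $\varepsilon$ is that of a uniformizer $\varpi$ of $E$. Likewise the weights $\omega_i$ give a valuation $\overline w$ on $k_E[[H]]$, with graded ring $k_E[X]$. Let $\mathfrak a\subset k_E[X]$ be the ideal of symbols of the reduction $\overline I$ of $I$.

\medskip\noindent\textbf{Step 2: for large $\nu$, all symbols of $\cD(H)I$ lie in $\mathfrak a[\varepsilon^{\pm1}]$.}
Choose finitely many $\phi_l\in I$ such that the symbols of the $\overline\phi_l$ generate $\mathfrak a$. For large $\nu$, the $w_\nu$-symbol of $\phi_l$ is the symbol of $\overline\phi_l$.

Let $\phi\in I$. Write $\overline\phi=\sum\overline\gamma_l\overline\phi_l$ with $\overline w(\overline\gamma_l\overline\phi_l)\ge\overline w(\overline\phi)$, and lift the $\overline\gamma_l$ with Teichm\"uller coefficients. Then $w_\nu(\gamma_l\phi_l)\ge p^{-\nu}\overline w(\overline\phi)\ge w_\nu(\phi)$. By torsion-freeness, $\phi-\sum\gamma_l\phi_l=\varpi\phi'$ with $\phi'\in I$. Iterating, we get $\phi=\sum\gamma'_l\phi_l$ with $w_\nu(\gamma'_l\phi_l)\ge w_\nu(\phi)$. So the symbol of $\phi$ lies in $\mathfrak a[\varepsilon^{\pm1}]$. The claim follows, since $I[1/p]$ is dense in $\cD(H)I$.

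\medskip\noindent\textbf{Step 3: symbols of central elements.}
In $\cD(H)$ we have $Y_i=\log(1+b_i)$. By the inequalities on $\omega_i$, the term of degree $p^\nu$ is the only one of minimal valuation. So $w_\nu(Y_i)=\omega_i-\nu$, and the symbol of $Y_i$ is $\pm\overline p^{\,-\nu}X_i^{p^\nu}$. Here $\overline p$ is the symbol of $p$, and the sign does not depend on $i$.

Let $0\ne P\in\mathrm{Sym}^j(\fg)^G$ with $j\ge1$. Let $\overline P\in\F_p[\overline p^{\pm1}][Y]$ be its initial form, when $p$ has weight $1$ and $Y_i$ has weight $\omega_i$. Let $z\in Z(\fg)$ have leading term $P$. By assumption, $z$ minus a constant lies in $\cD(H)I$. An ordered monomial of degree $j'$ in the $Y_i$ has valuation $-j'\nu$ plus a constant. So the terms of degree less than $j$ are negligible for large $\nu$, and Step 2 gives $\overline P(X^{p^\nu})\in\mathfrak a[\varepsilon^{\pm1}]$. Let $P'\in\F_p[Y]$ be the coefficient of a power of $\overline p$ in $\overline P$. Then $P'(X)^{p^\nu}=P'(X^{p^\nu})\in\mathfrak a$. Thus $\overline P$ vanishes on the zero locus $\mathcal V\subset\overline\F_p^{\,dn^2}$ of $\mathfrak a$.

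\medskip\noindent\textbf{Step 4: the dimension of $\mathcal V$.}
Choose a $\Q_p$-linear form $\ell$ on $L$ that maps the maximal ideal of $\cO_L$, but not $\cO_L$, into $\Z_p$. For the pairing $\ell(\mathrm{tr}\,AB)$, the lattice dual to $\fP^a$ is $\fP^{1-a}$. So the basis dual to $(x_i)$ satisfies $x_i^*\in\fP^{h-a_i}$, and it induces bases of $\fP^a/\fP^{a+1}$ for $0\le a<h$. We identify $\gr L=k_L[u^{\pm1}]$ and $\bigoplus_a\fP^a/\fP^{a+1}=M_n(k_L[u^{\pm1}])$.

The $j$-th coefficient of the characteristic polynomial of $\sum x_i^*Y_i$ lies in $L\otimes_{\Q_p}\mathrm{Sym}^j(\fg)^G$. The number $\eta=(h-a_i)/h+\omega_i$ is independent of $i$. So all terms of this coefficient have weight at least $j\eta$. Its part of weight $j\eta$ is the corresponding coefficient for the matrix $\sum\overline x_i^*Y_i$ over $\gr L$.

Expand the coefficient in a $\Q_p$-basis of $L$ whose symbols form a basis of $\gr L$ over $\gr\Q_p$. The components are invariant polynomials $P$. Each component of the part of weight $j\eta$ is either zero or the initial form $\overline P$. By Step 3, the matrix $\sum y_i\overline x_i^*$ is nilpotent for every $y\in\mathcal V$. Since $k_L\otimes\overline\F_p=\overline\F_p^{\,f}$, this embeds $\mathcal V$ in $\cN^f$, with $\cN$ as in Lemma \ref{cone}. So $\mathcal V$ has codimension at least $dn^2-dn(n-1)/2=c$.

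It follows that $\Ext^i_{k_E[X]}(k_E[X]/\mathfrak a,k_E[X])=0$ for $i<c$. By the spectral sequence of the filtration, the same holds for $k_E[[H]]/\overline I$ over $k_E[[H]]$. By torsion-freeness and Nakayama's lemma, it holds for $\cO_E[[H]]/I$ over $\cO_E[[H]]$. Inverting $p$ gives the theorem. \qed

\end{document}
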